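\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\newtheorem{propletter}[thmletter]{Proposition}
\newtheorem{corletter}[thmletter]{Corollary}
\newtheorem{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{remintro}{Remark}

\newcommand{\bA}{\mathbb A}
\newcommand{\bE}{\mathbb E}
\newcommand{\bK}{\mathbb K}
\newcommand{\bL}{\mathbb L}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
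\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\title{On Fujita's freeness conjecture in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Fujita's freeness conjecture, with its sharp constant, in all sufficiently large characteristics, provided that the canonical divisor is at most a fixed multiple of the polarization. The threshold for the characteristic depends only on this multiple and on the dimension. In particular, for every $n$ there is a $p_0$ such that $|2K_X+(2n+2)A|$ is basepoint-free for every smooth projective $n$-fold $X$ in characteristic $p\geq p_0$ and every ample divisor $A$. For $n\geq2$, this is the optimal form of a conjecture of Murayama. In the same characteristics, $|(n+1)A|$ is basepoint-free if $K_X$ is trivial, and $|(n+2)K_X|$ is basepoint-free if $K_X$ is ample.
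\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

How much of an ample divisor must be added to the canonical divisor before the sum has no basepoints? Fujita \cite{Fuj} predicted that $|K_X+(n+1)A|$ is basepoint-free for every ample divisor $A$ on a smooth projective $n$-fold $X$. Over $\mathbb C$, Angehrn and Siu \cite{AS} proved this with a quadratic function in place of $n+1$, and Han \cite{Han} with a linear one. The sharp statement is the subject of a recent preprint of OpenAI \cite{OAI}. All of these arguments produce their sections from a vanishing theorem of Kodaira type.

In positive characteristic, Fujita's prediction is correct when $A$ is itself basepoint-free \cite{Smi,Kee}, but it is false in general. For every prime $p$ and every $m$, Gu, Zhang and Zhang \cite{GZZ} construct a polarized surface in characteristic $p$ on which $|K_X+mA|$ has a basepoint. This led Murayama to the following substitute.

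\begin{conjecture}[\cite{Mur}]\label{conj}
For each $n$ there is a pair of positive integers $(e,f)$ such that $|eK_X+fA|$ is basepoint-free whenever $A$ is an ample divisor on a smooth projective $n$-fold $X$ over an algebraically closed field.
\end{conjecture}

For surfaces one may take $(e,f)=(2,6)$, by \cite{SB,DF,Che}. By \cite{MS}, the conjecture amounts to a uniform lower bound for Seshadri constants of adjoint divisors. The strongest earlier result that we know of beyond surfaces is due to R\"osler \cite{Ros}: on a smooth threefold, given a point $x$ and $\delta>0$, only finitely many curves $C$ through $x$ have $(K_X+6A).C/\mult_xC<1/(2\sqrt2)-\delta$. R\"osler also asks for the lexicographically smallest pair $(e,f)$ in Conjecture \ref{conj}, and mentions $(n,n(n+1))$ as a possibility.

We show that for $n\geq2$ the smallest pair is $(2,2n+2)$ in all but finitely many positive characteristics. This follows from a sharp Fujita theorem, which says that a counterexample in large characteristic must have $K_X$ large compared to $A$.

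\subsection{Strategy and main results}

The varieties in Conjecture \ref{conj} do not form a bounded family and need not lift to characteristic zero. Hence the complex theorem cannot be spread out to them. We instead take a limit of their formal neighbourhoods at a point as $p\to\infty$. For this limit to retain enough sections, a fixed multiple of the polarization has to be very ample. Our first step provides such a multiple.

\begin{propletter}[Proposition \ref{prop:uniform}]\label{propA}
For positive integers $n$ and $a$ there is an explicit $r=r(n,a)$ with the following property. Let $X$ be a smooth projective $n$-fold in any positive characteristic, and let $M$ be an ample divisor such that $aM-K_X$ is nef. Then $rM$ is very ample. If moreover $M^d.Z\geq r$ for all subvarieties $Z$ of dimension $d>0$, then $K_X+M$ is very ample.
\end{propletter}

Taking $M=K_X+mA$ already gives Conjecture \ref{conj} with $e=2$ and a very large $f$. The proof follows Demailly's bootstrap \cite{Dem} and its algebraic version by Ein, Lazarsfeld and Nakamaye \cite{ELN}. Their differentiation of sections is replaced by the Frobenius trace, used as in \cite{Kee,Sch}.

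Now suppose that we have counterexamples to the sharp statement in characteristics tending to infinity. The Taylor series of sections of multiples of $rM$ converge, along an ultrafilter, to a linear series of formal power series in characteristic zero. Limits of this kind were used for log canonical thresholds in \cite{dFM,BHMM}. Our series may be infinite-dimensional in every positive degree, so it need not come from a projective variety. Nevertheless, it inherits the lower bounds for degrees of subvarieties (Lemma \ref{lem:degree}). We find in it a log canonical divisor of small degree that has the closed point as a log canonical centre (Theorem \ref{thm:formal}). Convergence of $F$-pure thresholds carries this information back to large characteristic, where the Frobenius trace produces the required section.

\begin{thmletter}[Section \ref{sec:main}]\label{thmB}
For positive integers $n$ and $a$ there is a number $p_0(n,a)$ with the following property. Let $X$ be a smooth projective $n$-fold over an algebraically closed field of characteristic $p\geq p_0(n,a)$, let $x\in X$ be a closed point, and let $M$ be an ample divisor such that $aM-K_X$ is nef. If
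\[
M^d.Z>n^d
\]
for every subvariety $Z\ni x$ of dimension $d>0$, then $x$ is not a basepoint of $|K_X+M|$.

In particular, if $A$ is ample and $aA-K_X$ is nef, then $|K_X+mA|$ is basepoint-free for all $m\geq n+1$.
\end{thmletter}

The construction of the log canonical divisor adapts the method of \cite{OAI}. There, a weighted exponential sum of vanishing orders is minimized, and positive-dimensional centres are excluded by semicontinuity, a tangential variation and the Brunn--Minkowski inequality. That argument works in one degree at a time on a projective variety of finite volume. We sum over many degrees and also minimize over a scale parameter, which makes the volume irrelevant. Our proof does not use any statement from \cite{OAI}.

The case $a=1$ has the following consequences.

\begin{corletter}\label{corC}
Let $X$ be a smooth projective $n$-fold over an algebraically closed field of characteristic $p\geq p_0(n,1)$, and let $A$ be an ample divisor.
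\begin{enumerate}
\item $|2K_X+mA|$ is basepoint-free for all $m\geq2n+2$. In particular, $\varepsilon(K_X+(n+2)A;x)\geq1/2$ at every point $x$.
\item If $-K_X$ is nef, then $|K_X+mA|$ is basepoint-free for all $m\geq n+1$.
\item If $L$ is nef and $K_X+L$ is ample, then $|m(K_X+L)|$ is basepoint-free for all $m\geq n+2$.
\end{enumerate}
For $n\geq2$, the pair $(2,2n+2)$ is the lexicographically smallest one for which Conjecture \ref{conj} holds in characteristic $p$.
\end{corletter}

\begin{remintro}
By \cite{GZZ}, the number $p_0(n,a)$ cannot be chosen independently of $a$ when $n\geq2$. Our proof does not give an explicit value for it. We do not know whether Corollary \ref{corC} holds for the finitely many remaining primes.
\end{remintro}

\subsection{Notation and basic definitions}

\begin{itemize}
\item Varieties are integral and defined over an algebraically closed field. They are projective unless called affine. Divisors are Cartier.
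\item In characteristic $p$, the letter $q=p^e$ denotes a power of $p$, and $F^e$ is the $e$-th iterate of the Frobenius. The ideal $I^{[q]}$ is generated by the $q$-th powers of the elements of $I$.
\item $\bK$ is an algebraically closed field of characteristic zero, and $R=\bK[[z_1,\dots,z_n]]$. Its maximal ideal is $\fm$, and $\ord$ is the $\fm$-adic order. The dimension of a prime $\fp$ is $\dim R/\fp$. For a subspace $V\subseteq R$, we write $V|_\fp$ for its image in $R/\fp$.
\item $\bN$ contains $0$. For $\beta\in\bR_{\geq0}^d$ we put $|\beta|=\sum\beta_j$ and $\|\beta\|=\max\beta_j$.
\end{itemize}

\section{Preliminaries}

We collect what we need on the Frobenius trace, on log canonical thresholds of power series, and on limits as the characteristic tends to infinity.

\subsection{Seshadri constants and the Frobenius trace}\label{subsec:trace}

Let $X$ be a smooth $n$-fold in characteristic $p>0$. The Seshadri constant of an ample divisor $L$ at $x$ is
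\[
\varepsilon(L;x)=\inf_{C\ni x}\frac{L.C}{\mult_xC}.
\]
Its infimum over $x\in X$ is positive, and it is at least $1$ if $L$ is basepoint-free \cite[Section 5.1]{Laz}.

\begin{theorem}[{\cite[Corollary 3.2]{MS}}]\label{thm:MS}
If $L$ is ample and $\varepsilon(L;x)>2n$ for all $x\in X$, then $K_X+L$ is very ample.
\end{theorem}

The trace $\Tr\colon F^e_*\omega_X\to\omega_X$ is surjective and maps $F^e_*(I^{[q]}\omega_X)$ into $I\omega_X$. If $z_1,\dots,z_n$ are local coordinates at $x$, then $\Tr(g\,dz_1\wedge\dots\wedge dz_n)$ is nonzero at $x$ exactly when $(z_1\cdots z_n)^{q-1}$ occurs in the Taylor series of $g$; see \cite[Section 3]{MS}. If $H$ is very ample and $q\gg0$, Serre vanishing shows that
\begin{equation}\label{eq:regular}
F^e_*\cO_X(K_X+jH)\ \text{ is $0$-regular with respect to $H$ for all } j\geq(n+1)q .
\end{equation}
In particular, these sheaves are globally generated.

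\begin{lemma}\label{lem:division}
Let $x\in X$, and let $H$ be a very ample divisor such that $3H-K_X$ is basepoint-free. There is a section $h\in H^0((n+4)H)$ with $h(x)\neq0$ that has the following property. If $s,g_0,\dots,g_n\in H^0(H)$ and the $g_j$ have no common zero, then $sh=\sum g_jh_j$ for some $h_j\in H^0((n+4)H)$.
\end{lemma}

\begin{proof}
Take $q\gg0$ and put $\cF=F^e_*\cO_X(K_X+(n+1)qH)$. This sheaf is globally generated, and the trace maps it onto $\cO_X(K_X+(n+1)H)$. Choose $\tilde h\in H^0(\cF)$ and $u\in H^0(3H-K_X)$ such that $h=u\Tr(\tilde h)$ is nonzero at $x$.

The $g_j$ define a finite morphism to $\bP^n$, and the direct image of $\cF$ is $0$-regular by \eqref{eq:regular}. Mumford's theorem \cite[Theorem 1.8.3]{Laz} gives $s\tilde h=\sum g_j\tilde h_j$ with $\tilde h_j\in H^0(\cF)$. Put $h_j=u\Tr(\tilde h_j)$.
\end{proof}

\subsection{Thresholds of formal power series}

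We use log resolutions and log canonical thresholds on $\Spec R$ as in \cite[Section 2]{dFM}. By a \emph{valuation} we always mean a quasi-monomial valuation $v$ on $R$. This means that there are a proper birational morphism $Y\to\Spec R$ with $Y$ regular, a point $\zeta\in Y$, and regular parameters $y_1,\dots,y_s$ of $\cO_{Y,\zeta}$ in which $v$ is monomial with positive real weights. The case $s=0$ is the trivial valuation. The \emph{centre} of $v$ is the prime $\{v>0\}\subset R$, and the \emph{log discrepancy} is
\[
\cA(v)=\sum_iv(y_i)+v(K_{Y/R}).
\]
It is independent of the choices, and one can arrange that $K_{Y/R}$ is defined at $\zeta$ by a monomial in the $y_i$. For a nonzero proper ideal $\fa$, the threshold $\lct(\fa)$ is the minimum of $\cA(v)/v(\fa)$. See \cite[Sections 3--6]{JM} for these facts.

\begin{definition}
For $f=(f_1,\dots,f_\rho)$ with $f_j\in\fm$ and for $b\in\bR_{\geq0}^\rho$, put
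\[
c_f(b)=\inf\{\cA(v)\mid v(f_j)\geq b_j\text{ for all }j\}.
\]
\end{definition}

This function is nondecreasing and positively homogeneous in $b$. Multiples of $\ord$ show that $c_f(b)\leq n\|b\|$.

\begin{lemma}\label{lem:threshold}
Assume that the $f_j$ are nonzero.
\begin{enumerate}
\item The infimum is attained, and $c_f(b)\geq b_j/\ord(f_j)$ for all $j$.
\item We have $c_f(b+b')\leq c_f(b)+c_f(b')$. In particular, $|c_f(b)-c_f(b')|\leq n\max_j|b_j-b_j'|$.
\item If the $f_j$ vary in a finite-dimensional subspace of $\fm$, then $f\mapsto c_f(b)$ is lower semicontinuous in the Zariski topology.
\item If $g_j\in R[[t]]$ and $g_j|_{t=0}=f_j$, then $c_f(b)\leq c_g(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a log resolution of $\prod f_j$. Retracting a valuation to a monomial valuation on this resolution preserves the numbers $v(f_j)$ and does not increase $\cA$. These monomial valuations form finitely many simplicial cones, on which $\cA$ is linear and positive away from the vertex. So the infimum is attained.

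Let $b\neq0$ be rational, and choose an integer $m>0$ such that $m/b_j$ is an integer whenever $b_j>0$. Then
\begin{equation}\label{eq:c-lct}
c_f(b)=m\lct(\fa),\qquad \fa=\bigl(f_j^{m/b_j}\mid b_j>0\bigr).
\end{equation}
If $f'_j\equiv f_j$ modulo $\fm^s$, then $(f_j')^{m/b_j}$ is integral over $\fa+\fm^{ms/\|b\|}$. We have $\lct(\fa+\fm^l)\leq\lct(\fa)+n/l$ by \cite[Corollary 2.10]{dFM}. By symmetry, this gives
\[
|c_f(b)-c_{f'}(b)|\leq n\|b\|/s .
\]
By monotonicity and homogeneity, $c_f(b)$ can be approximated, uniformly in $f$, by its values at rational vectors. It therefore suffices to prove the remaining assertions for polynomials and rational vectors.

In that case, the inequality in (1) is the standard bound $\lct(f_j)\geq1/\ord(f_j)$. By \eqref{eq:c-lct}, assertions (3) and (4) are the semicontinuity and restriction theorems for log canonical thresholds \cite[Section 9.5]{Laz}. For (2) we use Takagi's summation formula for multiplier ideals, in the form \cite[Corollary 2]{JoM}:
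\[
\mathcal J\bigl((\fa_1+\dots+\fa_\rho)^c\bigr)=\sum_{c_1+\dots+c_\rho=c}\mathcal J\bigl(\fa_1^{c_1}\cdots\fa_\rho^{c_\rho}\bigr).
\]
The left side is trivial at the origin exactly when one of the summands is. Together with \eqref{eq:c-lct}, this yields
\[
c_f(b)=\sup\Bigl\{\sum u_jb_j\Bigm| u_j\geq0,\ \sum u_j\operatorname{div}(f_j)\text{ is klt at the origin}\Bigr\},
\]
which is subadditive in $b$.
\end{proof}

\subsection{Limits in the characteristic}\label{subsec:limits}

Let $(\Bbbk_i)_{i\in\bN}$ be algebraically closed fields whose characteristics tend to infinity, and fix a nonprincipal ultrafilter $\cU$ on $\bN$. A statement holds for \emph{almost all} $i$ if it holds on a member of $\cU$. The ultraproduct $\bK$ of the $\Bbbk_i$ is algebraically closed of characteristic zero.

Put $R_i=\Bbbk_i[[z_1,\dots,z_n]]$, with maximal ideal $\fm_i$. Every sequence $f_i\in R_i$ has a \emph{limit} $f\in R$, formed coefficient by coefficient. Taking limits is a ring homomorphism. Conversely, a subvariety $Y$ of a projective space over $\bK$ gives subschemes $Y_i$ over $\Bbbk_i$, by representing the coefficients of its equations by sequences. For almost all $i$, the scheme $Y_i$ is a variety of the same dimension and degree as $Y$, because these are constructible conditions on the coefficients.

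The $F$-pure threshold of a nonzero proper ideal $\fa\subset R_i$ is
\[
\fpt(\fa)=\lim_{q\to\infty}\frac1q\max\{j\mid\fa^j\not\subseteq\fm_i^{[q]}\}.
\]

\begin{lemma}\label{lem:fpt}
Let $f_i\in\fm_i$ have limit $f\neq0$, and let $l\in\bN$. Then $\fpt(f_i\fm_i^l)$ converges along $\cU$ to $\lct(f\fm^l)$.
\end{lemma}

\begin{proof}
Adding the $s$-th power of the maximal ideal changes either threshold by at most $n/s$, by \cite[Proposition 4.4]{TW} and \cite[Corollary 2.10]{dFM}. The ideals $f_i\fm_i^l+\fm_i^s$ are generated by a fixed number of polynomials of bounded degree, whose limits generate $f\fm^l+\fm^s$. For ideals generated in bounded degree, the $F$-pure thresholds at the origin converge along $\cU$ to the log canonical threshold of the limit \cite[Theorem 4.1 and Corollary 4.2]{BHMM}. Now let $s\to\infty$.
\end{proof}

\section{Lower bounds for Seshadri constants in positive characteristic}

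In this section, $X$ is a smooth $n$-fold in an arbitrary characteristic $p>0$. We first show that a small Seshadri constant forces a subvariety of small degree.

\begin{lemma}\label{lem:small}
Let $H$ be very ample with $H-K_X$ nef, and let $t_0$ be an integer with $\varepsilon(H;x)<t_0$ for some $x\in X$. Put $t_{j+1}=(n+4)t_j+n$. Then there is a subvariety $Z$ of dimension $d>0$ with $H^d.Z\leq t_n^n$.
\end{lemma}

\begin{proof}
We may assume that $H^n>t_n^n$. Put $\Lambda_k(t)=H^0(X,\fm_x^{kt}\otimes\cO_X(kH))$, and let $B(t)$ be the intersection of the base loci of the $\Lambda_k(t)$ for $k\geq1$. Counting conditions gives
\begin{equation}\label{eq:count}
\dim\Lambda_k(t)\geq(H^n-t^n)\frac{k^n}{n!}-O(k^{n-1}).
\end{equation}
Thus $B(t_0)\subseteq\dots\subseteq B(t_n)\neq X$. The set $B(t_0)$ contains every curve $C$ with $H.C<t_0\mult_xC$, and such a curve exists. Choose an increasing chain of irreducible components of the $B(t_j)$ containing it. Two consecutive members of this chain coincide. Hence there is a subvariety $Z$ of dimension $0<d<n$ that is a component of both $B(t)$ and $B(t')$, where $t=t_j$ and $t'=t_{j+1}$ for some $j$.

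We claim that every $s\in\Lambda_k(t')$ has multiplicity at least $k$ at every point $y\in Z$. Suppose not, and put $s'=s^{\lfloor q/k\rfloor}$ with $q\gg0$. Then $\mult_ys'<q$, so $s'\notin\fm_y^{[q]}$. Also $\mult_xs'\geq(q-k)t'\geq(t'-1)q$, so $s'\in(\fm_x^{t'-n})^{[q]}$. Multiplication by $s'$ followed by the trace gives a map
\[
F^e_*\cO_X\bigl(K_X+((n+2)q-k\lfloor q/k\rfloor)H\bigr)\longrightarrow\cO_X(K_X+(n+2)H).
\]
It is surjective at $y$, and its image vanishes to order at least $t'-n=(n+4)t$ at $x$. Its source is globally generated by \eqref{eq:regular}. So some section of $K_X+(n+2)H$ vanishes to order at least $(n+4)t$ at $x$ and is nonzero at $y$. As $2H-K_X$ is ample, for $l\gg0$ we can multiply the $l$-th power of this section by a section of $l(2H-K_X)$ that is nonzero at $y$. The product lies in $\Lambda_{l(n+4)}(t)$, which contradicts $y\in B(t)$. This proves the claim.

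Now take $k$ so divisible that the base locus of $\Lambda_k(t')$ is $B(t')$. Let $\pi$ be the blow-up of its base ideal. Write $\pi^*H=P_k+E_k$, where $kP_k$ is the basepoint-free moving part and $E_k$ is an effective $\bQ$-divisor. Intersect $d$ general members of $|H|$ with $n-d$ general members of $\Lambda_k(t')$. The intersection has $H^d.Z$ isolated points on $Z$, each of multiplicity at least $k^{n-d}$ by the claim. Outside $B(t')$ it is finite of length $k^{n-d}P_k^{n-d}.\pi^*H^d$. All other components contribute nonnegatively, since $H$ is very ample \cite[Section 12.2]{Ful}. Therefore
\[
P_k^n\leq P_k^{n-d}.\pi^*H^d\leq H^n-H^d.Z .
\]
Fujita approximation holds in every characteristic \cite[Theorem 3.3]{LM}. Applied on the blow-up of $x$, together with \eqref{eq:count}, it gives $\liminf_kP_k^n\geq H^n-(t')^n$. Hence $H^d.Z\leq(t')^n\leq t_n^n$.
\end{proof}

\begin{proposition}\label{prop:uniform}
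For positive integers $n$ and $a$, put $t_0=2n(a+2)+1$, define $t_n$ as in Lemma \ref{lem:small}, and put $r=a+t_n^n$. Let $M$ be an ample divisor on $X$ such that $aM-K_X$ is nef.
\begin{enumerate}
\item We have $\varepsilon(M;x)>2n/(r-a)$ for all $x$, and both $rM$ and $3rM-K_X$ are very ample.
\item If $M^d.Z\geq r$ for all subvarieties $Z$ of dimension $d>0$, then $K_X+M$ is very ample.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\varepsilon=\inf_x\varepsilon(M;x)>0$, and suppose that $\varepsilon\leq2n$. Let $r_0=a+1+\lfloor2n/\varepsilon\rfloor$. The divisor
\[
r_0M-K_X=(r_0-a)M+(aM-K_X)
\]
is ample, and all its Seshadri constants exceed $2n$. So $r_0M$ is very ample by Theorem \ref{thm:MS}. Since $r_0\varepsilon<t_0$, Lemma \ref{lem:small} gives a subvariety $Z$ of dimension $d>0$ with
\[
r_0^d\,M^d.Z\leq t_n^n=r-a .
\]
This is impossible under the hypothesis of (2). In that case $\varepsilon>2n$, and (2) follows from Theorem \ref{thm:MS}.

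In general, the inequality gives $\varepsilon>2n/r_0\geq2n/(r-a)$, and the bound $\varepsilon>2n/(r-a)$ is trivial when $\varepsilon>2n$. For the rest of (1), apply Theorem \ref{thm:MS} to $rM-K_X$ and to $3rM-2K_X$.
\end{proof}

\section{Log canonical centres in formal linear series}

This section takes place in characteristic zero and involves no projective variety.

\begin{definition}
A \emph{formal linear series} is a chain of $\bK$-subspaces $\bK=V_0\subseteq V_1\subseteq\dots$ of $R$ with $V_kV_l\subseteq V_{k+l}$ and $z_1,\dots,z_n\in V_1$. The $V_k$ may have infinite dimension.
\end{definition}

\begin{theorem}\label{thm:formal}
Let $V_\bullet$ be a formal linear series, $\sigma>0$ a real number and $J$ a positive integer. Assume that
\begin{equation}\label{eq:hyp}
d!\,\dim V_J|_\fp\geq\sigma^d(J+n)^d
\end{equation}
for every prime $\fp\subset R$ of dimension $d\geq1$. Then for every $\theta>n/\sigma$ there are positive integers $k,l,m$ and a nonzero $f\in V_k\cap\fm$ such that
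\[
\frac{k+l}{m}<\theta\qquad\text{and}\qquad\lct(f\fm^l)<\frac1m<\lct(f).
\]
\end{theorem}

We keep these hypotheses throughout the section, and put $J'=J+n$.

\begin{lemma}\label{lem:finite}
There is a formal linear series $V'_\bullet\subseteq V_\bullet$ that satisfies \eqref{eq:hyp} and has $\dim V_k'<\infty$ for all $k$.
\end{lemma}

\begin{proof}
Choose finite-dimensional subspaces $W_1\subseteq W_2\subseteq\dots$ of $V_J$ such that $W_l$ surjects onto $V_J/(V_J\cap\fm^l)$. Fix $d\geq1$ and put $h=\sigma^d(J')^d/d!$. We claim that for some $l$ we have $\dim W_l|_\fp\geq h$ for all primes $\fp$ of dimension $d$.

Let $G_l$ be the set of subspaces $Q\subseteq W_l\cap\fm$ with $\dim W_l/Q<h$ and $\dim R/QR\geq d$. The last condition says that $R/(QR+\fm^s)$ has length at least $\binom{s+d-1}{d}$ for all $s$. So $G_l$ is closed in a finite union of Grassmannians.

Suppose that the claim fails. Then for every $l$, the chains $Q_1\subseteq\dots\subseteq Q_l$ with $Q_j\in G_j$ form a nonempty projective scheme. The images of the spaces of longer chains in this scheme are closed, so they stabilize. It follows that there is an infinite chain. The ideals $Q_lR$ also stabilize, so they lie in a single prime $\fp$ of dimension $d$. Then $\dim W_l|_\fp<h$ for all $l$. Hence the image of $V_J$ in $R/(\fp+\fm^l)$ has dimension less than $h$ for all $l$. Krull's intersection theorem gives $\dim V_J|_\fp<h$, contrary to \eqref{eq:hyp}.

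Take an $l$ that works for all $d\leq n$. Let $V'_\bullet$ be generated by $1,z_1,\dots,z_n$ in degree $1$ and by $W_l$ in degree $J$.
\end{proof}

From now on we assume that the $V_k$ are finite-dimensional. For a valuation $v$, let $\gr_v^bV_k$ be the quotient of $\{g\in V_k\mid v(g)\geq b\}$ by $\{g\in V_k\mid v(g)>b\}$. For $\lambda>0$ put
\[
S_k(\lambda,v)=\sum_be^{-\lambda b}\dim\gr_v^bV_k .
\]
This is the minimum of $\sum_je^{-\lambda v(g_j)}$ over all bases $(g_j)$ of $V_k$.

The next lemma adds vanishing at a general point of the centre of $v$, and then specializes that point to the closed point.

\begin{lemma}\label{lem:move}
Fix $N\geq1$ and $\lambda>0$, and let $v$ be a valuation whose centre $\fp$ has dimension $d\geq1$. There are finitely many real numbers $b_\alpha$, and finite sets $\Sigma_{\alpha,0}\subseteq\dots\subseteq\Sigma_{\alpha,N}\subset\bN^d$, such that the following hold for $0\leq k\leq N$.
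\begin{enumerate}
\item $S_k(\lambda,v)=\sum_\alpha\#\Sigma_{\alpha,k}\,e^{-\lambda b_\alpha}$.
\item Put $\ell_{\alpha,k}=(d!\,\#\Sigma_{\alpha,k})^{1/d}$. If $\ell_{\alpha,k}>0$ and $k+J'\leq N$, then $\ell_{\alpha,k+J'}\geq\ell_{\alpha,k}+\sigma J'$.
\item For every sufficiently small $\epsilon>0$ there is a valuation $v_\epsilon$, independent of $k$, with
\[
\cA(v_\epsilon)\leq\cA(v)+\epsilon d,\qquad
S_k(\lambda,v_\epsilon)\leq\sum_\alpha\sum_{\beta\in\Sigma_{\alpha,k}}e^{-\lambda(b_\alpha+\epsilon|\beta|)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Choice of an arc.} Let $b$ range over the finitely many values of $v$ on $V_N\setminus\{0\}$. Consider the ideals $\fa_b=\{v\geq b\}$ and $\fa_{>b}=\{v>b\}$ of $R$. The quotient $G_b=\fa_b/\fa_{>b}$ is a finite torsion-free $R/\fp$-module, and it contains $\gr_v^bV_k$.

Describe $v$ by $Y$, $\zeta$ and $y_1,\dots,y_s$. Choose an affine neighbourhood $U$ of $\zeta$ on which $K_{Y/R}$ is defined by a monomial in the $y_i$, and on which the $y_i$ cut out a regular integral subscheme $T$ with generic point $\zeta$. The valuation ideals of $v$ on $U$ are generated by monomials in the $y_i$, because these monomial ideals are primary to $T$.

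The image of $T$ contains a dense open subset of $\Spec R/\fp$. We can therefore choose a one-dimensional prime $\fq\supseteq\fp$ in this image at which $R/\fp$ is regular and all $G_b$ are free. The normalization of $R/\fq$ is $\bK[[t]]$; let $\gamma_j(t)$ be the image of $z_j$ in it. Put
\[
R'=R[[t]],\qquad\fn=(z_1-\gamma_1(t),\dots,z_n-\gamma_n(t)),\qquad\bL=\bK((t)),\qquad B=(R'/\fp R')_\fn .
\]
The prime $\fn$ lies over $\fq$, and $R\to R'$ is a regular homomorphism. So $B$ is a regular local ring of dimension $d$ with coefficient field $\bL$. Choose regular parameters $\xi_1,\dots,\xi_d$ of $B$ among the $z_j-\gamma_j(t)$. They come from $V_1\otimes_\bK\bL$, and $\widehat B=\bL[[\xi_1,\dots,\xi_d]]$.

\emph{The sets $\Sigma_{\alpha,k}$.} The map $(R/\fp)\otimes_\bK\bL\to\widehat B$ is injective. As $G_b$ embeds in a free $R/\fp$-module, the map $G_b\otimes_\bK\bL\to G_b\otimes_R\widehat B$ is injective too. Choose an ordered basis of each free module $G_b\otimes_RB$. Denote all these basis vectors by $\mathbf e_\alpha$, and let $b_\alpha$ be the value of $b$ belonging to $\mathbf e_\alpha$.

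Order the monomials $\xi^\beta\mathbf e_\alpha$ first by $|\beta|$, then lexicographically in $\beta$, and then by $\alpha$. The initial monomial of a nonzero element is its smallest one. Let $\Sigma_{\alpha,k}$ be the set of $\beta$ for which $\xi^\beta\mathbf e_\alpha$ is the initial monomial of an element of $\gr_v^{b_\alpha}V_k\otimes\bL$. The number of initial monomials of a finite-dimensional space equals its dimension, which proves (1).

Let $\Gamma\subset\bN^d$ be the set of initial exponents of $V_J|_\fp\otimes\bL$. By \eqref{eq:hyp}, we have $(d!\,\#\Gamma)^{1/d}\geq\sigma J'$. Multiplication by $V_J\otimes\bL$ and by squarefree monomials in the $\xi_j$ gives
\[
\Sigma_{\alpha,k}+\Gamma+\{0,1\}^d\subseteq\Sigma_{\alpha,k+J'} .
\]
Now (2) is the Brunn--Minkowski inequality for the sets $\Sigma_{\alpha,k}+[0,1]^d$ and $\Gamma+[0,1]^d$.

\emph{A valuation on $R'$.} Let $Y'$ and $T'$ be the base changes of $Y$ and $T$ to $R'$. They are regular, and $K_{Y'/R'}$ is the pull-back of $K_{Y/R}$. The fibre of $T'$ over $\fn$ is nonempty; let $\zeta'$ be one of its generic points. Then $\dim\cO_{T',\zeta'}\leq\dim B=d$. So $y_1,\dots,y_s$ can be completed to regular parameters of $\cO_{Y',\zeta'}$ by at most $d$ further elements. Let $w$ be the monomial valuation with weight $v(y_i)$ on $y_i$ and weight $\epsilon$ on the further parameters. For small $\epsilon$ it has centre $\fn$, and
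\[
\cA(w)\leq\cA(v)+\epsilon d,\qquad w(\fn)\geq\epsilon,\qquad w\geq v\text{ on }R .
\]

For each $\alpha$ and $\beta\in\Sigma_{\alpha,k}$, choose $g_{\alpha,\beta}\in(V_k\cap\fa_{b_\alpha})\otimes\bL$ whose class has initial monomial $\xi^\beta\mathbf e_\alpha$. These elements form a basis of $V_k\otimes\bL$, and
\[
g_{\alpha,\beta}\in\bigl(\fn^{|\beta|}\fa_{b_\alpha}+\fa_{>b_\alpha}\bigr)R'_\fn .
\]
Since $\fa_{>b}$ is finitely generated, we have $v(\fa_{>b})>b$. So for small $\epsilon$,
\begin{equation}\label{eq:w}
w(g_{\alpha,\beta})\geq b_\alpha+\epsilon|\beta| .
\end{equation}

\emph{Specialization.} The valuation $w$ is trivial on $\bL$. Hence the lattice $V_N\otimes\bK[[t]]\subset R'$ has a $\bK[[t]]$-basis $(g_j)$ compatible with its filtration by $w$. Write $\bar g=g|_{t=0}$; the $\bar g_j$ form a basis of $V_N$. Apply parts (1) and (4) of Lemma \ref{lem:threshold} to those $g_j$ with $w(g_j)>0$. We obtain a valuation $v_\epsilon$ on $R$ with $\cA(v_\epsilon)\leq\cA(w)$ and $v_\epsilon(\bar g_j)\geq w(g_j)$ for all $j$. By compatibility, $v_\epsilon(\bar g)\geq w(g)$ for every $g$ in the lattice.

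For every real $c$, the space $\{g\in V_k\otimes\bL\mid w(g)\geq c\}$ therefore specializes to a subspace of $V_k$, of the same dimension, on which $v_\epsilon\geq c$. Together with \eqref{eq:w}, this proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
Choose $0<\tau<\sigma$ and $n<\nu\leq n+1$ with $\nu/\tau<\theta$. Then choose $\lambda_0>0$ small and $C$ large such that
\begin{equation}\label{eq:constants}
\sigma\,\frac{\lambda J'}{e^{\lambda J'}-1}\Bigl(1-\frac{2n+4}{C}\Bigr)-\frac\lambda2>\tau\qquad\text{for all }0<\lambda\leq\lambda_0 .
\end{equation}
Let $N>\max\{2J',C/\lambda_0\}$ be an integer, to be taken large in Step 2.

\emph{Step 1: a minimization problem.} Call a basis $f_0,\dots,f_\rho$ of $V_N$ \emph{adapted} if $f_0=1$, the other members lie in $\fm$, and each $V_k$ with $k\leq N$ is spanned by an initial segment. Let $k_j$ be the least $k$ with $f_j\in V_k$; it does not depend on the adapted basis. For $\lambda\in[C/N,\lambda_0]$, an adapted basis $f$ and $b\in\bR_{\geq0}^\rho$, put $b_0=0$ and
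\[
\Phi(\lambda,f,b)=\log\sum_{j=0}^\rho e^{-\lambda(k_j+b_j)}+\tau c_f(b)+\nu\log\lambda ,
\]
where $c_f$ is formed with $f_1,\dots,f_\rho$. The first term is nonnegative.

For fixed $b$, the minimum of $c_f(b)$ over $f$ is attained, by Lemma \ref{lem:threshold}(3) and because the space of adapted bases is Noetherian. This minimum is continuous in $b$ by Lemma \ref{lem:threshold}(2). It tends to infinity with $\|b\|$ by Lemma \ref{lem:threshold}(1), since $\ord$ is bounded on $V_N\setminus\{0\}$. So $\Phi$ attains its minimum. From now on $(\lambda,f,b)$ is a minimizer, and $v$ is a valuation computing $c_f(b)$. Minimality forces $b_j=v(f_j)$.

For a valuation $w$, put
\[
S(w)=(1-e^{-\lambda})\sum_{k\geq0}e^{-\lambda k}S_{\min\{k,N\}}(\lambda,w).
\]
Every adapted basis $g$ satisfies $\sum_je^{-\lambda(k_j+w(g_j))}\geq S(w)$. Equality holds exactly when $g$ is also compatible with the filtration by $w$. Such a basis exists, since two filtrations of a vector space can be split simultaneously, and subtracting constants preserves compatibility. It follows that $f$ is compatible with $v$, and that
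\begin{equation}\label{eq:min}
\log S(v)+\tau\cA(v)\leq\log S(w)+\tau\cA(w)\qquad\text{for every valuation }w .
\end{equation}
Put $\pi_j=e^{-\lambda(k_j+b_j)}/S(v)$, so that $\sum\pi_j=1$.

\emph{Step 2: the mean degree.} Test $\Phi$ at $\lambda_1=C/N$, with an adapted basis $g$ compatible with $\ord$ and the vector $(\ord g_j)$. The sum in the first term is at most $\sum_{\beta\in\bN^n}e^{-\lambda_1|\beta|}=(1-e^{-\lambda_1})^{-n}$. Thus
\[
\min\Phi\leq n\log\frac{\lambda_1}{1-e^{-\lambda_1}}+\tau n+(\nu-n)\log\lambda_1 ,
\]
which tends to $-\infty$ as $N\to\infty$. On the other hand, $\Phi(\lambda_0,\cdot,\cdot)\geq\nu\log\lambda_0$. Fix $N$ so large that these two bounds force $\lambda<\lambda_0$. Then $\partial\Phi/\partial\lambda\geq0$ at the minimizer, which gives
\begin{equation}\label{eq:meandegree}
\lambda\sum_j\pi_jk_j\leq\lambda\sum_j\pi_j(k_j+b_j)\leq\nu .
\end{equation}

\emph{Step 3: the centre of $v$ is $\fm$.} Suppose that the centre has dimension $d\geq1$, and apply Lemma \ref{lem:move}. For $k>N$, put $\Sigma_{\alpha,k}=\Sigma_{\alpha,N}$ and $\ell_{\alpha,k}=\ell_{\alpha,N}$. Give each triple $(k,\alpha,\beta)$ with $k\geq0$ and $\beta\in\Sigma_{\alpha,k}$ the mass
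\[
(1-e^{-\lambda})\,e^{-\lambda(k+b_\alpha)}/S(v).
\]
By Lemma \ref{lem:move}(1), this is a probability measure; write $\bE$ for its expectation. Lemma \ref{lem:move}(3) and \eqref{eq:min} give $\log\bE[e^{-\lambda\epsilon|\beta|}]+\tau\epsilon d\geq0$ for small $\epsilon>0$. Letting $\epsilon\to0$, we obtain
\begin{equation}\label{eq:upper}
\lambda\,\bE|\beta|\leq\tau d .
\end{equation}

We now bound $\bE|\beta|$ from below. The variable $k$ is distributed as $k_j+k'$, where $j$ has law $(\pi_j)$ and $k'\in\bN$ has law $(1-e^{-\lambda})e^{-\lambda k'}$. So $\lambda\bE[k]\leq\nu+1\leq n+2$ by \eqref{eq:meandegree}. Since $N-J'\geq N/2$ and $\lambda N\geq C$, Markov's inequality gives
\begin{equation}\label{eq:markov}
\Pr(k\leq N-J')\geq1-\frac{2n+4}{C}.
\end{equation}
The difference $\ell_{\alpha,k+J'}^{d+1}-\ell_{\alpha,k}^{d+1}$ is always nonnegative. By Lemma \ref{lem:move}(2), it is at least $(d+1)\sigma J'\ell_{\alpha,k}^d$ when $k\leq N-J'$. Multiply by $e^{-\lambda(k+b_\alpha)}$ and sum over $k$ and $\alpha$. As the mass of the pair $(k,\alpha)$ is proportional to $e^{-\lambda(k+b_\alpha)}\ell_{\alpha,k}^d$, this yields
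\begin{equation}\label{eq:ell}
(e^{\lambda J'}-1)\,\bE[\ell_{\alpha,k}]\geq(d+1)\,\sigma J'\,\Pr(k\leq N-J').
\end{equation}
Among subsets of $\bR^d_{\geq0}$ of volume $\ell^d/d!$, the simplex $\{|\beta|\leq\ell\}$ has the smallest mean of $|\beta|$, namely $d\ell/(d+1)$. Applying this to the sets $\Sigma_{\alpha,k}+[0,1]^d$ gives
\[
\bE|\beta|\geq\frac{d}{d+1}\,\bE[\ell_{\alpha,k}]-\frac d2 .
\]
Together with \eqref{eq:ell}, \eqref{eq:markov} and \eqref{eq:constants}, this shows that $\lambda\bE|\beta|>\tau d$, contrary to \eqref{eq:upper}.

\emph{Step 4: the divisor.} Put $u_j=\lambda\pi_j/\tau>0$ for $1\leq j\leq\rho$. For any valuation $w$, Lemma \ref{lem:threshold}(2) gives $c_f(b+\epsilon\,w(f))\leq c_f(b)+\epsilon\cA(w)$, where $w(f)=(w(f_j))_j$. Varying $b$ in this direction, and also rescaling $b$, we get from minimality
\[
\sum_ju_jw(f_j)\leq\cA(w)\quad\text{for all }w,\qquad\sum_ju_jv(f_j)=\cA(v).
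\]
Moreover, $\sum u_jk_j\leq\nu/\tau$ by \eqref{eq:meandegree}.

Choose a rational $\eta>0$ with $\nu/\tau+\eta<\theta$. Since $v(\fm)>0$ by Step 3, there are rational numbers $0<u_j'<u_j$ with
\[
\sum_ju_j'v(f_j)+\eta\,v(\fm)>\cA(v).
\]
Let $m$ be a common denominator of $\eta$ and the $u_j'$. The element $\prod f_j^{mu_j'}$ and the integers $k=m\sum u_j'k_j$, $l=m\eta$ and $m$ have the required properties.
\end{proof}

\section{Results on adjoint linear systems in large characteristic}\label{sec:main}

We now prove Theorem \ref{thmB}. Fix $n$ and $a$, and suppose that no $p_0(n,a)$ exists. Then there are triples $(X_i,M_i,x_i)$ over algebraically closed fields $\Bbbk_i$, with characteristics tending to infinity, that satisfy the hypotheses of the theorem, but for which $x_i$ is a basepoint of $|K_{X_i}+M_i|$. We use the notation of Section \ref{subsec:limits}.

Let $r$ be as in Proposition \ref{prop:uniform} and put $H_i=rM_i$. Then $H_i$ and $3H_i-K_{X_i}$ are very ample. Since intersection numbers are integers, every subvariety $Z\ni x_i$ of dimension $d>0$ satisfies
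\begin{equation}\label{eq:delta}
H_i^d.Z\geq\delta_d,\qquad\text{where }\delta_d=r^d(n^d+1).
\end{equation}
Choose $s_i\in H^0(H_i)$ with $s_i(x_i)\neq0$, and put $V_{k,i}=s_i^{-k}H^0(kH_i)$. Choose local coordinates at $x_i$ that belong to $V_{1,i}$, and use them to regard the $V_{k,i}$ as subspaces of $R_i$. Let $V_k\subseteq R$ be the set of limits of sequences $f_i\in V_{k,i}$. Then $V_\bullet$ is a formal linear series.

\begin{lemma}\label{lem:degree}
For every prime $\fp\subset R$ of dimension $d\geq1$ and every $k\geq\max\{\delta_d,n+4\}$, we have
\[
\dim V_k|_\fp\geq\delta_d\binom{k-\delta_d+1+d}{d}.
\]
\end{lemma}

\begin{proof}
We may assume that $V_{n+4}|_\fp$ is finite-dimensional. Choose a basis $1,y_1,\dots,y_\mu$ of $V_1|_\fp$ with the $y_j$ in the maximal ideal. Put
\[
Y=\Spec\bK[y_1,\dots,y_\mu]\subseteq\bA^\mu_\bK ,
\]
where $\bK[y_1,\dots,y_\mu]$ is the subring of $R/\fp$ generated by the $y_j$. This is an affine variety through the origin. Its completed local ring there surjects onto $R/\fp$, so $\dim Y\geq d$. We write $\deg Y$ for the degree of its projective closure.

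It suffices to find algebraically independent $u_1,\dots,u_d\in V_1|_\fp$, and $\delta_d$ elements of $V_{\delta_d-1}|_\fp$ that are linearly independent over $\bK(u)$. Indeed, we can then multiply these elements by all monomials in $u$ of degree at most $k-\delta_d+1$.

If $\dim Y>d$, choose $d+1$ algebraically independent elements of $V_1|_\fp$ and use the powers of the last one. If $\dim Y=d$, choose the $u_j$ general, so that $[\bK(Y):\bK(u)]=\deg Y$. The $\bK(u)$-spans of the successive powers of $V_1|_\fp$ increase strictly until they fill $\bK(Y)$. So it remains to prove that $\deg Y\geq\delta_d$ when $\dim Y=d$.

As $V_1|_\fp$ is finite-dimensional, the restriction map $\varphi\colon V_1\to V_1|_\fp$ factors through $V_1/(V_1\cap\fm^l)$ for some $l$. This quotient is the ultraproduct of the spaces $V_{1,i}/(V_{1,i}\cap\fm_i^l)$, which have bounded dimension. Identify $V_1|_\fp$ with the space of affine linear functions on $\bA^\mu_\bK$. Then $\varphi$ is the limit of linear maps $\varphi_i$ from $V_{1,i}$ to the affine linear functions on $\bA^\mu_{\Bbbk_i}$. For almost all $i$, the map $\varphi_i$ is surjective, sends $1$ to $1$, and satisfies $\varphi_i(g)(0)=g(x_i)$. It thus embeds $\bA^\mu_{\Bbbk_i}$ linearly in the projective space $\bP(H^0(H_i))\supseteq X_i$, and sends the origin to $x_i$.

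From $Y$ we obtain affine varieties $Y_i\subseteq\bA^\mu_{\Bbbk_i}$ through the origin, of dimension $d$ and degree $\deg Y$. We claim that $Y_i\subseteq X_i$ for almost all $i$. By \eqref{eq:delta}, this will finish the proof.

Let $h\in V_{n+4}$ be the limit of the sections given by Lemma \ref{lem:division}. It is a unit in $R$. Let $B\subseteq R/\fp$ be the finitely generated domain generated by $V_{n+4}|_\fp$ and $1/h$. The morphism $\Spec B\to Y$ is dominant, so its image contains a nonempty open set $Y\cap\{\psi\neq0\}$, where $\psi$ is a polynomial. Represent $\psi$ by polynomials $\psi_i$ of bounded degree.

Suppose that the claim fails. For almost all $i$ we can then choose a point $P_i\in Y_i\setminus X_i$ with $\psi_i(P_i)\neq0$. The limit $P\in Y(\bK)$ lifts to a $\bK$-point of $\Spec B$. Since $P_i\notin X_i$, there are $n+1$ hyperplanes through $P_i$ with no common point on $X_i$. Apply Lemma \ref{lem:division} to their equations and to $s_i$, and pass to the limit. We obtain
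\[
h=g_0h_0+\dots+g_nh_n,\qquad g_j\in V_1,\quad h_j\in V_{n+4},\quad\varphi(g_j)(P)=0 .
\]
Modulo $\fp$ this is an identity in $B$. At a point above $P$, its right side vanishes, while its left side is invertible. This contradiction proves the claim.
\end{proof}

\begin{remark}
Very ampleness of the $H_i$ alone would not give Lemma \ref{lem:degree}. Consider smooth hypersurfaces in $\bP^{n+1}$ of degree $i\to\infty$ whose tangent hyperplane at $x_i$ has contact of order $i$. Their limit series is that of $\bP^n$, which has degree $1$. The bound on $K_{X_i}$ excludes this behaviour through Lemma \ref{lem:division}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thmB}]
Choose $\sigma>rn$ with $\sigma^d<\delta_d$ for $1\leq d\leq n$. By Lemma \ref{lem:degree}, the series $V_\bullet$ satisfies \eqref{eq:hyp} for large $J$. Apply Theorem \ref{thm:formal} with $\theta=1/r>n/\sigma$. We obtain $k,l,m$ and $f\in V_k\cap\fm$ with
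\[
r(k+l)<m,\qquad\lct(f\fm^l)<\frac1m<\lct(f).
\]
Write $f$ as the limit of elements $f_i\in V_{k,i}\cap\fm_i$. By Lemma \ref{lem:fpt}, we can fix an index $i$ such that
\[
\fpt(f_i\fm_i^l)<\frac1m<\fpt(f_i).
\]

Let $q$ be a large power of the characteristic of $\Bbbk_i$, and put $j=\lfloor q/m\rfloor$. Then
\[
f_i^j\notin\fm_i^{[q]},\qquad f_i^j\,\fm_i^{lj}\subseteq\fm_i^{[q]} .
\]
By the first relation, there is a monomial $z^\gamma$ such that $(z_1\cdots z_n)^{q-1}$ occurs in $z^\gamma f_i^j$. By the second, $|\gamma|<lj$. Hence $z^\gamma f_i^j$ lies in $V_{(k+l)j,i}$, so it is the local expression of a section of $r(k+l)jM_i$.

Since $r(k+l)<m$, the integer $q-r(k+l)j$ tends to infinity with $q$. For large $q$, the divisor $K_{X_i}+(q-r(k+l)j)M_i$ is therefore basepoint-free. We may also take $\gamma$ of maximal degree subject to $z^\gamma f_i^j\notin\fm_i^{[q]}$. Then $z^\gamma f_i^j$ is a nonzero scalar multiple of $(z_1\cdots z_n)^{q-1}$ modulo $\fm_i^{[q]}$, and this remains true after multiplication by a unit. Multiplying by a section of the above divisor that is nonzero at $x_i$, we get a section of $K_{X_i}+qM_i$ whose Taylor series contains $(z_1\cdots z_n)^{q-1}$. Its trace is a section of $K_{X_i}+M_i$ that is nonzero at $x_i$. This contradicts the choice of $(X_i,M_i,x_i)$.

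The last assertion of the theorem is the case $M=mA$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
The divisor $K_X+(n+1)A$ is nef by Mori's cone theorem \cite[Theorem III.1.2]{Kol}. In the three cases, take respectively
\[
M=K_X+mA,\qquad M=mA,\qquad M=L+(m-1)(K_X+L).
\]
Each time $M-K_X$ is nef, and $M$ is the sum of a nef divisor and $n+1$ times an ample divisor. So $M^d.Z\geq(n+1)^d$ for all subvarieties $Z$ of dimension $d>0$, and Theorem \ref{thmB} applies with $a=1$. The Seshadri bound in (1) holds because $2(K_X+(n+2)A)$ is ample and basepoint-free.

Finally, let $n\geq2$. The products of the surfaces of \cite{GZZ} with $\bP^{n-2}$ exclude every pair $(1,f)$ in characteristic $p$. Projective space excludes the pairs $(2,f)$ with $f<2n+2$.
\end{proof}

\end{document}
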